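\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{introex}{Example}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\def\AA{{\mathbb A}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\cC{{\mathcal C}}
\def\reg{{\rm reg}}
\def\Hom{{\rm Hom}}
\def\Sym{{\rm Sym}}
\def\Cl{{\rm Cl}}

\title[Odd cohomology below the pseudoindex]
{Fano varieties, total coordinate spaces \\
and odd cohomology below the pseudoindex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Iteration of Cox rings presents log terminal singularities and Fano varieties as quotients of factorial varieties. Topologically, this concerns the degrees one and two. We show that a smooth Fano variety of pseudoindex $\iota$ resembles a quotient of an affine space in all degrees up to $\iota$: in this range its odd homotopy groups are finite and its rational cohomology is a polynomial ring on generators of even degree. In particular, $\iota\ge 3$ forces $b_3=0$ in every dimension. The range is optimal for each $\iota$. We also treat log terminal Fano varieties and draw conclusions on total coordinate spaces, divisors and cycles of codimension two.
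\end{abstract}

\maketitle

\section{Introduction}

Let us first look at a smooth toric Fano variety $X$ over $\CC$. Its Cox ring is a polynomial ring, and $X$ is the quotient of an open set $\widehat X\subseteq\CC^r$ by a torus $H$. Recall that the \emph{pseudoindex} of a Fano variety is
$$
\iota \ := \ \min\{-K_X\cdot C; \ C\subseteq X \text{ a rational curve}\}.
$$
The complement of $\widehat X$ is a union of coordinate subspaces, and the primitive relations of the fan show that their codimensions are at least $\iota$. Thus $\widehat X$ is highly connected. In low degrees, $X$ has the cohomology of the classifying space of $H$: there are no odd classes and no relations.

Arzhantsev, Braun, Hausen and Wrobel~\cite{ABHW} obtained quotient presentations in a setting where the Cox ring is no longer polynomial. By iterating Cox rings, they wrote every log terminal singularity with a torus action of complexity one as a quotient of a factorial canonical one by a solvable reductive group. Braun extended the iteration to varieties of Fano type~\cite{Br1} and proved finiteness of the relevant fundamental groups~\cite{Br2}. Braun and Moraga~\cite{BM} then constructed, for any log terminal singularity, a factorial canonical cover with simply connected smooth locus.

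These results deal with fundamental groups and divisor classes. For a smooth Fano variety, the Cox ring is already factorial, and the iteration stops after one step. We ask what happens in higher degrees.

\begin{introex}
The quadric $X=V(T_1T_2+T_3T_4+T_5T_6)\subseteq\PP^5$ has a torus action of complexity one and pseudoindex four. Its Cox ring is a factorial platonic ring in the sense of~\cite{ABHW}. The punctured affine cone $\widehat X$ has the cohomology of $S^4\times S^5$. So, in contrast to the toric case, an even class of degree at most $\iota$ survives. The first odd class has degree $\iota+1$.
\end{introex}

Our main result says that, once even generators of higher degree are admitted, the toric picture holds for every smooth Fano variety. There is no assumption on the dimension, the Picard number or the presence of a group action.

\begin{introthm}\label{thm:smooth}
Let $X$ be a smooth complex Fano variety of pseudoindex $\iota$.
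\begin{enumerate}
\item For every odd $k\le\iota$, the group $\pi_k(X)$ is finite and $b_k(X)=0$ holds.
\item There are a polynomial ring $A$ on generators of even degree and a homomorphism of graded algebras $A\to H^*(X,\QQ)$ which is bijective in degrees at most $\iota$ and injective in degree $\iota+1$.
\end{enumerate}
\end{introthm}

\begin{introex}
Smooth cubic and quartic hypersurfaces of odd dimension $n\ge3$ have $b_n\ne0$, and their pseudoindices are $n-1$ and $n-2$. Thus, for every $\iota$, the vanishing can fail in the first odd degree beyond $\iota$. The Grassmannian ${\rm Gr}(r,2r)$ has $\iota=2r$, and the generators of its cohomology satisfy a relation of degree $\iota+2$.
\end{introex}

Theorem~\ref{thm:smooth} follows from a statement on singular varieties, where $\iota$ is a positive rational number.

\begin{introthm}\label{thm:lt}
Let $X$ be a complex Fano variety of pseudoindex $\iota$ with at most log terminal singularities. Let $k$ be odd with $3\le k<\iota+1$.
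\begin{enumerate}
\item The Hurewicz map $\pi_k(X_\reg)\to H_k(X,\QQ)$ is zero.
\item If $\pi_i(X_\reg)\otimes\QQ\to\pi_i(X)\otimes\QQ$ is onto for $2\le i\le k$, then $\pi_k(X)$ is finite.
\end{enumerate}
Moreover, if $\iota>2$ holds, then $H^3(X,\QQ)\to H^3(X_\reg,\QQ)$ is zero. If in addition $X$ has only quotient singularities, then $b_3(X)=0$.
\end{introthm}

\begin{introex}
The hypothesis in (ii) cannot be dropped. Let $X$ be the quotient of $(\PP^a)^3$ by the cyclic permutations of the factors, where $a\ge30$. Then $\iota\ge(a+1)/3>10$. The invariant ring $\QQ[x_1,x_2,x_3]^{\ZZ/3\ZZ}$ has four generators and a relation of cohomological degree $12$. Hence $\pi_{11}(X)$ is infinite.
\end{introex}

We return to Cox rings. The total coordinate space $\overline X$ of a smooth Fano variety is factorial and has canonical singularities, see~\cite{ADHL,GOST}. It contains the characteristic space $\widehat X$, a torus bundle over $X$.

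\begin{introthm}\label{thm:cox}
Let $X$ be a smooth complex Fano variety of pseudoindex $\iota$.
\begin{enumerate}
\item Neither $\widehat X$ nor the link of the anticanonical cone over $X$ has rational cohomology in an odd degree $k\le\iota$.
\item If $\iota\ge3$, then $\overline X_\reg$ is simply connected and has finite $\pi_2$ and $\pi_3$.
\item If $2s\le\iota+1$, then $\Sym^s\Cl(X)_\QQ\to H^{2s}(X,\QQ)$ is injective. In particular, any $s$ prime divisors on $X$ have a common point.
\item If $\iota\ge3$, then the cycle map ${\rm CH}^2(X)\to H^4(X,\ZZ)$ is injective.
\end{enumerate}
\end{introthm}

Earlier work on the pseudoindex mainly concerns the second Betti number. The generalized Mukai conjecture $b_2(X)(\iota-1)\le\dim(X)$, see~\cite{Wi,BCDD}, has recently been proved in~\cite{OAI}; we do not use it. Closest to our results is Casagrande's theorem~\cite[Thm.~1.2]{Ca}, by which any two prime divisors meet if $\iota\ge3$. Theorem~\ref{thm:cox}~(iii) extends this to any number of divisors. Watanabe~\cite{Wa} characterizes complete flag varieties by $\iota\ge2$ and a definite quadratic relation among divisor classes; we find that for $\iota\ge 3$ there is no quadratic relation at all. For $b_3$ and the higher odd Betti numbers, we know of no previous vanishing result of this kind.

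The proof compares two properties of the spaces $F_d$ of very free curves $f$ of degree $d$ with $f(0)=f(\infty)=x$. An odd rational homotopy class of degree $k$ yields a class $v$ of even degree $k-1$ on the loop space, and no power of $v$ vanishes. By Section~\ref{sec:loops}, each power $v^j$ stays non-zero on some $F_d$. By Section~\ref{sec:sections}, it is then non-zero on a subvariety of $F_d$ whose curves degenerate only to chains of about $j(k-1)/\iota$ links. By Section~\ref{sec:weights}, the Hodge theoretic weight of $v^j$ requires about $j$ links. Letting $j$ grow gives $k-1\ge\iota$. For homotopy classes arising from relations, one counts all nodes instead of the links, and both numbers double.

\section{Very free curves and the loop space}\label{sec:loops}

We work over $\CC$, and cohomology has rational coefficients. In Sections~\ref{sec:loops} to~\ref{sec:weights}, $X$ is a Fano variety of dimension $n$ and pseudoindex $\iota$ with at most log terminal singularities, and $U:=X_\reg$. By~\cite{Ta}, $X$ is simply connected.

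A morphism $f\colon\PP^1\to U$ is \emph{very free} if $f^*T_U$ is ample. For any $x,y\in U$ there is a very free $f$ with $f(\infty)=x$ and $f(0)=y$. For smooth $X$, this is classical~\cite[IV.3.9, V.2.13]{Ko}. For singular $X$, it is~\cite[Thm.~1.1, Cor.~1.2]{XX}, which builds on~\cite{Xu}. These two preprints enter only here.

\begin{construction}
Fix $x\in U$. Let $G$ be the manifold of all very free $f\colon\PP^1\to U$ with $f(\infty)=x$. For $d\in\ZZ_{>0}$ set
$$
F_d \ := \ \{f\in G;\ f(0)=x,\ \deg f^*(-K_X)=d\}.
$$
This is a smooth quasiprojective variety, possibly empty or disconnected, of pure dimension $d-n$. Let $\lambda(f)$ be the path obtained by restricting $f$ to the positive real axis, run from $\infty$ to $0$. This defines a continuous map $\lambda\colon F_d\to\Omega X$ to the space of loops based at $x$.
\end{construction}

\begin{proposition}\label{prop:loops}
Let $T$ be a connected compact polyhedron and $\omega\colon T\to\Omega U$ continuous. Then there are $d$ and a continuous map $f\colon T\to F_d$ such that $\lambda\circ f$ and $\omega$ are homotopic as maps to $\Omega X$.
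\end{proposition}

The principle that rational curves approximate loop spaces goes back to Segal~\cite{Se}, see also~\cite{CJS,St}. We prove the form needed here directly, by the usual technique of smoothing chains of free curves~\cite[II.7]{Ko}.

\begin{remark}\label{rem:subm}
Let $\pi\colon M\to M'$ be a submersion of manifolds and $K\subseteq M$ compact. Fix a Riemannian metric on $M'$. Then there is a $\delta>0$ with the following property: if $f\colon S\to K$ is continuous, then every continuous $g\colon S\to M'$ which is $\delta$-close to $\pi\circ f$ lifts continuously to $M$. Indeed, choose a horizontal distribution and lift the short geodesics from $\pi(f(s))$ to $g(s)$.
\end{remark}

\begin{lemma}\label{lem:cube}
Every continuous map $g\colon[0,1]^p\to U$ lifts along the submersion $G\to U$, $f\mapsto f(0)$.
\end{lemma}

\begin{proof}
We use induction on $p$. The case $p=0$ was recalled above. Write the cube as $S\times[0,1]$ with $S=[0,1]^{p-1}$.

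\smallskip\noindent
\emph{Step 1: short intervals.}
Given $[\tau',\tau'']\subseteq[0,1]$, choose a path $\theta\mapsto(\zeta(\theta),\varrho(\theta))$ in $[0,\infty]\times[\tau',\tau'']$ consisting of three monotone pieces. First $\zeta$ runs from $\infty$ to $1$ while $\varrho=\tau'$. Then $\varrho$ runs from $\tau'$ to $\tau''$ while $\zeta=1$. Finally $\zeta$ runs from $1$ to $0$ while $\varrho=\tau''$. We claim that every $\tau_0\in[0,1]$ has a neighbourhood such that, for any $[\tau',\tau'']$ inside it, there is a continuous family of very free maps $h_{s,\theta}$ with
\begin{equation}\label{eq:bridge}
h_{s,\theta}(\infty)=g(s,\tau'),\qquad
h_{s,\theta}(\zeta(\theta))=g(s,\varrho(\theta)),\qquad
h_{s,\theta}(0)=g(s,\tau'').
\end{equation}

For $z\in\PP^1$ let $D_z\subseteq\PP^1$ be the subscheme $[\infty]+[z]+[0]$. The pairs consisting of a point $z$ and a morphism $D_z\to U$ form a smooth variety $\mathcal H$. Restriction $(z,h)\mapsto(z,h|_{D_z})$ is a submersion to $\mathcal H$ on the manifold of all $(z,h)$ with $h\colon\PP^1\to U$ and $H^1(h^*T_U(-3))=0$. Such $h$ are very free.

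By induction, $g(\cdot,\tau_0)$ has a lift $s\mapsto f_s\in G$. The rational functions
$$
\varphi_z(t) \ := \ \frac{t(t-z)}{(1+z)(t+1)^3},\qquad z\in[0,\infty],
$$
have degree three and zero divisor $D_z$, and they depend continuously on $z$. The pairs $(z,f_s\circ\varphi_z)$ thus form a compact subset of the above manifold, and $f_s\circ\varphi_z$ is constant on $D_z$ with value $g(s,\tau_0)$.

Now let $D_{\zeta(\theta)}\to U$ be the morphism which is constant on each connected component and takes the values in~\eqref{eq:bridge}. It is well defined and continuous in $(s,\theta)$: on the first piece of the path the values at $\infty$ and $\zeta$ agree, and on the last one those at $\zeta$ and $0$. For $\tau',\tau''$ near $\tau_0$, this map to $\mathcal H$ is uniformly close to the one given by the constant morphisms $g(s,\tau_0)$. Remark~\ref{rem:subm} proves the claim.

\smallskip\noindent
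\emph{Step 2: a family of chains.}
Subdivide $[0,1]$ into $l$ intervals to which Step~1 applies, and let $h^1,\dots,h^l$ be the resulting families. Run through the $l$ paths one after another, with a common parameter $\theta$. Extend $h^i_{s,\theta}$ to all $\theta$ by keeping it constant before and after its own path. Let $h^0_s\in G$ lift $g(s,0)$. Consider the smooth surface
$$
\mathcal S \ := \ \{(t_0,\dots,t_l,\varepsilon);\ t_{i-1}=\varepsilon t_i \text{ for } i=1,\dots,l\}
\ \subseteq\ (\PP^1)^{l+1}\times\CC,
$$
where the equations are read in homogeneous form. Denote the section $t_0=\dots=t_l=\infty$ by $\infty$. For $\varepsilon\ne0$, the fibre $\mathcal S_\varepsilon$ is a $\PP^1$ with coordinate $t_0$. The fibre $\mathcal S_0$ is a chain $C_0\cup\dots\cup C_l$, where $C_i$ has coordinate $t_i$ and $0\in C_{i-1}$ is glued to $\infty\in C_i$.

By~\eqref{eq:bridge}, the $h^i$ fit together to a continuous family of morphisms $h_{s,\theta}\colon\mathcal S_0\to U$ sending $\infty$ to $x$. Along the $i$-th path let $z(\theta)\in C_i$ be the point $t_i=\zeta(\theta)$. Then $z(\theta)$ is continuous and
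$$
h_{s,\theta}(z(\theta)) \ = \ g(s,\varrho(\theta)),
$$
where $\varrho$ is now a monotone surjection onto $[0,1]$.

\smallskip\noindent
\emph{Step 3: smoothing.}
For $0\le\varepsilon\le1$, the function $\sum t_i/(1+t_i)$ maps the non-negative real locus of $\mathcal S_\varepsilon$ homeomorphically onto $[0,l+1]$. Keeping its value fixed, we extend $z(\theta)$ to a continuous family $z_\varepsilon(\theta)\in\mathcal S_\varepsilon\setminus\{\infty\}$.

Let $M$ be the space of pairs $(z,h)$, where $z\in\mathcal S_\varepsilon$ for some $\varepsilon$ and $h\colon\mathcal S_\varepsilon\to U$ is a morphism with $h(\infty)=x$, such that $h^*T_U(-\infty)$ has vanishing $H^1$ and is generated at $z$ by global sections. These conditions are open. By deformation theory, $M$ is smooth and
$$
M\ \to\ \mathcal S\times U,\qquad (z,h)\ \mapsto\ (z,h(z))
$$
is a submersion. The bundle $h_{s,\theta}^*T_U(-\infty)$ is globally generated on each component of the chain. Hence it is globally generated with vanishing $H^1$, and $(z(\theta),h_{s,\theta})$ lies in $M$.

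By Remark~\ref{rem:subm}, the map $(s,\theta)\mapsto(z_\varepsilon(\theta),g(s,\varrho(\theta)))$ lifts to $M$ for small $\varepsilon>0$. The resulting morphisms $\PP^1\to U$ are very free by the definition of $M$. Translating $z_\varepsilon(\theta)$ to $0$, we obtain a lift of $g(s,\varrho(\theta))$ to $G$.

Finally, $\varrho$ is a uniform limit of homeomorphisms $\varrho'$. The maps $g(s,\varrho(\varrho'^{-1}(\tau)))$ converge uniformly to $g$, and they all lift to one compact subset of $G$. So $g$ lifts, again by Remark~\ref{rem:subm}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:loops}]
Let $T'$ be the cone obtained from $T\times[0,1]$ by collapsing $T\times\{0\}$, and set $g(a,\tau):=\omega(a)(\tau)$. As a contractible compact polyhedron, $T'$ is a retract of a cube. So Lemma~\ref{lem:cube} gives a lift $f\colon T'\to G$ of $g$. It maps $T=T\times\{1\}$ to some $F_d$.

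We now have two lifts of $g$ to the space of paths in $X$ starting at $x$, namely $\lambda\circ f$ and the one given by the initial segments of the loops $\omega(a)$. As $T'$ is contractible and $\Omega X$ is connected, they are homotopic through lifts. Restriction to $T$ gives the assertion.
\end{proof}

\section{Families with few degenerations}\label{sec:sections}

Embed $X\subseteq\PP^N$ by a very ample multiple $-mK_X$. Degrees of curves will be anticanonical degrees. We regard $f\in F_d$ as a stable map with the marked points $\infty$ and $0$. A \emph{limit} of a subvariety $\Lambda\subseteq F_d$ is a stable map in the closure of the image of $\Lambda$ in $\overline M_{0,2}(\PP^N,md)$. Its \emph{spine} is the minimal chain of components containing both marked points.

From now on, $x\in U$ is very general. The point of the following statement is that the bounds do not depend on $d$.

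\begin{proposition}\label{prop:section}
Assume $\iota\ge2$. Let $d,J\in\ZZ_{>0}$ and set $b:=(J+n+2)/\iota$. Then there is a smooth closed subvariety $\Lambda\subseteq F_d$ such that
\begin{enumerate}
\item the restriction $H^J(F_d)\to H^J(\Lambda)$ is injective,
\item every limit of $\Lambda$ has at most $2b$ nodes, and its spine has at most $b+1$ components.
\end{enumerate}
\end{proposition}

The first lemma takes care of the singularities. For smooth $X$, it amounts to the freeness of rational curves through a very general point. Choose a resolution $\pi\colon X'\to X$ which is an isomorphism over $U$ and such that $E=\sum E_i=\pi^{-1}(X\setminus U)$ is a simple normal crossing divisor. Write
$$
K_{X'}+E \ = \ \pi^*K_X+\sum a_iE_i.
$$
Log terminality means $a_i>0$. A morphism $h\colon\PP^1\to X$ meeting $U$ lifts to $h'\colon\PP^1\to X'$. For $t\in\PP^1$ we set $a(h,t):=\sum a_i\,{\rm ord}_t(h'^*E_i)$.

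\begin{lemma}\label{lem:dimension}
The morphisms $h\colon\PP^1\to X$ with $h(\infty)=x$ fall into countably many algebraic families such that the family containing $h$ has dimension at most
$$
\deg h^*(-K_X) \ + \sum_{h(t)\notin U}(1-a(h,t)).
$$
\end{lemma}

\begin{proof}
Stratify the space of all $h'\colon\PP^1\to X'$ with $h'(\infty)\notin E$ into countably many smooth irreducible varieties $S$ such that the reduced preimage of $E$ in $S\times\PP^1$ is \'etale over $S$. Being very general, $x$ is a regular value of all evaluation maps $S\to X'$ at $\infty$.

Take $h'\in S$ with $h'(\infty)=x$. Let $\mathcal F\subseteq h'^*T_{X'}$ be generated by $h'^*T_{X'}(-\log E)$ and the image of $T_{\PP^1}$. Near a point $t_0$ with $h'(t_0)\in E$, a local equation of $E_i$ pulls back to $S\times\PP^1$ as a unit times a power of $t-t_0(s)$. Hence $(t-t_0)\partial_th'$ is logarithmic, and so is $\partial_sh'+(\partial_st_0)\partial_th'$ for every tangent vector $\partial_s$ of $S$. We conclude $T_{h'}S\subseteq H^0(\mathcal F)$ and
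$$
\deg\mathcal F \ \le \ -\deg h'^*(K_{X'}+E)+|h'^{-1}(E)|.
$$
The right hand side is the asserted bound. As $x$ is a regular value, $\mathcal F$ is generated by global sections at $\infty$, hence everywhere. So $\dim S\le\deg\mathcal F+n$, and the fibre of $S$ over $x$ has dimension at most $\deg\mathcal F$.
\end{proof}

We use the following space of based quasimaps, compare~\cite{Gi}.

\begin{construction}
Set $D:=md$ and let $\hat x\in\CC^{N+1}$ represent $x$. Let $\AA$ be the affine space of all polynomials
$$
P(t) \ = \ \hat x\,t^D+p_1t^{D-1}+\dots+p_D,\qquad p_i\in\CC^{N+1}.
$$
Then $F_d$ is a locally closed subvariety of $\AA$; let $\overline F$ be its closure. Rescaling $t$ defines a $\CC^*$-action on $\AA$ which preserves $F_d$ and gives $p_i$ the weight $i$. Its only fixed point is $o:=\hat x\,t^D$.

For $P\in\overline F$, let $q$ be the monic greatest common divisor of the entries. We denote by $\overline F(e,u)$ the constructible set of all $P\in\overline F$ such that $q$ has degree $me$ and exactly $u$ distinct roots in $\CC^*$.
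\end{construction}

\begin{lemma}\label{lem:strata}
We have $\dim\overline F(e,u)\le d-e+u+1$.
\end{lemma}

\begin{proof}
For $P\in\overline F(e,u)$, the quotient $P/q$ defines a morphism $h\colon\PP^1\to X$ of degree $d-e$ with $h(\infty)=x$. We claim that $h(t)\notin U$ and $q(t)\neq0$ imply $a(h,t)\ge1$.

Near such a point $t$, the map $h$ is a uniform limit of maps $f\in F_d$. Let $\eta$ generate $\mathcal O_X(mK_X)$ on a neighbourhood $W$ of $h(t)$. The $m$-th roots of $\eta$ form an \'etale cover of $W\cap U$. Take a small circle around $t$. Its images under the maps $f$ bound discs in $W\cap U$ and thus lift to closed loops. The same then holds for its image under $h$. So the section of $h'^*\mathcal O(m(K_{X'}+E))$ given by $\eta$ has an $m$-th root along the circle. Its order at $t$ is $m\,a(h,t)$. Therefore the positive number $a(h,t)$ is an integer, which proves the claim.

Let $w$ be the number of roots $t\in\CC^*$ of $q$ with $h(t)\notin U$. Only these points and $t=0$ can contribute positively to the sum in Lemma~\ref{lem:dimension}. Thus $h$ belongs to one of countably many families of dimension at most $d-e+w+1$. For given $h$ and $w$, the polynomial $q$ depends on at most $u-w$ parameters.
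\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:section}]
The monomials of weight $D!$ define a morphism $\psi$ from $\AA\setminus\{o\}$ to a projective space. Its fibres are finite unions of $\CC^*$-orbits. Set $c:=d-n-J-2$. If $c\le0$, put $\Lambda:=F_d$. Otherwise put $\Lambda:=F_d\cap\psi^{-1}(L)$ with a general linear subspace $L$ of codimension $c$. Then $\Lambda$ is smooth and $\CC^*$-invariant.

We use the Lefschetz theorem of Goresky and MacPherson~\cite[II.1.2]{GM}. For a morphism from a smooth connected variety $F$ to a projective space with all non-empty fibres of dimension one, it says that the inclusion of the preimage of a general linear subspace of codimension $c$ is $(\dim F-c-1)$-connected. Properness is not required. For the components of $F_d$, this number is $J+1$. This proves~(i).

Next, let $P\in\overline F(e,u)\setminus\{o\}$ lie in the closure of $\Lambda$. Then
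\begin{equation}\label{eq:budget}
e-u \ \le \ J+n+2 \ = \ \iota b.
\end{equation}
For $c\le0$, this follows from $e\le d$. For $c>0$, the general subspace $L$ meets $\psi(\overline F(e,u)\setminus\{o\})$, which has dimension at most $d-e+u$ by Lemma~\ref{lem:strata}. Hence $d-e+u\ge c$, and this is~\eqref{eq:budget}.

Now take a limit of $\Lambda$, and let $C_\infty$ be its component containing the marked point $\infty$. The other components form trees attached to $C_\infty$. There are trees $T_1,\dots,T_u$ without marked points, and a possibly empty tree $T_0$ leading to the marked point $0$. Let $e_i$ be the degree of $T_i$, and $e:=\sum e_i$. Choose a coordinate $t$ on $C_\infty$ with its pole at $\infty$ and its zero at $T_0$, or at the second marked point if $T_0$ is empty. Let $T_i$ be attached at $t_i\in\CC^*$ for $i\ge1$.

Take a sequence in $\Lambda$ converging to our limit. After rescaling by $\CC^*$, the coordinates on the domains converge to $t$. The corresponding polynomials then converge to
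$$
P \ = \ t^{me_0}(t-t_1)^{me_1}\cdots(t-t_u)^{me_u}P_\infty,
$$
where $P_\infty$ has coprime entries and represents the map on $C_\infty$; to see this, follow the zeros of a general linear form. By stability, $P_\infty$ is non-constant or $u\ge1$ holds. So $P\ne o$, and~\eqref{eq:budget} applies.

Let $s_i$ be the number of non-contracted components of $T_i$ and $s:=\sum s_i$. Each of them has degree at least $\iota$. Thus
$$
s \ \le \ e/\iota \ \le \ b+u/\iota .
$$
Root the dual graph at $C_\infty$ and treat the marked point $0$ as an extra leaf. By stability, each contracted component of a $T_i$ has at least two successors. Hence $T_i$ has at most $2s_i-1$ components for $i\ge1$, and $T_0$ has at most $2s_0$. So the number of nodes is at most $2s-u\le2b$, where we use $\iota\ge2$.

Every component of the spine inside $T_0$ is non-contracted or carries a side branch with a non-contracted component. So the spine has at most $1+s_0\le1+s-u\le1+b$ components.
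\end{proof}

\section{Weights of loop classes}\label{sec:weights}

We use the following facts from mixed Hodge theory~\cite{De}. Morphisms are strict for the weight filtration $W$. The weights on $H^i$ are at most $i$ for a projective variety and at least $i$ for a smooth one. Moreover, we need~\cite[4.5.2, 4.6.1]{Sa}:
\begin{itemize}
\item[$(*)$] Let $K$ be a bounded complex of mixed Hodge modules on a projective variety $Z$. If all stalks $H^a(K_z)$ have weights at most $a+w$, then $H^i(Z,K)$ has weights at most $i+w$.
\end{itemize}

The classes we study are Chen's iterated integrals of length one and two. We describe them by Beilinson's construction~\cite[Sec.~3]{DG}.

\begin{construction}\label{constr:sigma}
For $r=1,2$ define $Y_r\subseteq X^r$ by
$$
Y_1:=\{x\},\qquad Y_2:=\{y_1=x\}\cup\{y_1=y_2\}\cup\{y_2=x\}.
$$
Let $\Delta^r=\{0\le\tau_1\le\dots\le\tau_r\le1\}$. Evaluating loops at the $\tau_i$ gives a map of pairs $\Omega X\times(\Delta^r,\partial\Delta^r)\to(X^r,Y_r)$. Pulling back and integrating over $\Delta^r$, we obtain
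$$
\sigma_r\colon H^{i+r}(X^r,Y_r)\ \to\ H^i(\Omega X).
$$
For a based map $g\colon S^k\to X$ we write $\hat g\colon S^{k-1}\to\Omega X$ for the adjoint. Then $\langle\sigma_1(\alpha),\hat g\rangle=\pm\langle\alpha,g\rangle$ holds for $\alpha\in H^k(X,x)$.
\end{construction}

\begin{remark}\label{rem:mhs}
The map $\lambda^*\circ\sigma_r\colon H^{i+r}(X^r,Y_r)\to H^i(F_d)$ is a morphism of mixed Hodge structures. Indeed, set $Y_1':=\{\infty,0\}$ and $Y_2':=\{t_1=\infty\}\cup\{t_1=t_2\}\cup\{t_2=0\}$. Our map is the pullback along the morphism $F_d\times((\PP^1)^r,Y_r')\to(X^r,Y_r)$, followed by the K\"unneth projection onto $H^i(F_d)\otimes H^r((\PP^1)^r,Y_r')$. The last factor is one-dimensional of weight zero, and it is dual to the real simplex.
\end{remark}

\begin{proposition}\label{prop:vanish}
Let $k$ be odd with $3\le k<\iota+1$ and let $\gamma\in H^{k-1+r}(X^r,Y_r)$. Assume that $r=1$, or that $r=2$ and $H^{k+1}(X^2,Y_2)$ is pure of weight $k+1$. Then $\langle\sigma_r(\gamma),\hat g\rangle=0$ holds for every based map $g\colon S^k\to U$.
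\end{proposition}

For the next two lemmas, let $\Lambda\subseteq F_d$ be a smooth closed subvariety. Marking $\infty,0,1\in\PP^1$, we view $\Lambda$ inside the open part $M^\circ$ of irreducible curves in $M:=\overline M_{0,3}(\PP^N,md)$. The moduli stack is smooth with normal crossing boundary, the local branches of the boundary correspond to the nodes, and the coarse space $M$ is projective~\cite{FP}.

\begin{lemma}\label{lem:nodes}
If all limits of $\Lambda$ have at most $\nu$ nodes, then $\lambda^*$ maps $H^J(\Omega X)$ into $W_{J+\nu+1}H^J(\Lambda)$.
\end{lemma}

\begin{proof}
Let $Z\subseteq M$ be the closure of $\Lambda$. Its members have at most $\nu+1$ nodes. Let $\kappa\colon M^\circ\to M$ be the inclusion and $K:=(R\kappa_*\QQ)|_Z$. At a point $z$ with $l$ nodes, $H^a(K_z)$ is a direct summand of $\bigwedge^a\QQ(-1)^l$. It has weight $2a$ and vanishes for $a>l$. By $(*)$, the weights of $H^J(Z,K)$ are at most $J+\nu+1$.

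Choose an open neighbourhood $\mathcal N\subseteq\PP^N$ of $X$ retracting onto $X$, and a ball in $\mathcal N$ around $x$. The stable maps with image in $\mathcal N$ that send the first two marked points into the ball form an open neighbourhood $\mathcal U\subseteq M$ of $Z$. For $f\in\mathcal U\cap M^\circ$, close up the path $\lambda(f)$ by two segments in the ball and retract it to $X$. Up to homotopy, this extends $\lambda|_\Lambda$ to $\mathcal U\cap M^\circ$. So $\lambda^*$ factors as
$$
H^J(\Omega X)\ \to\ H^J(\mathcal U\cap M^\circ)=H^J(\mathcal U,R\kappa_*\QQ)\ \to\ H^J(Z,K)\ \to\ H^J(\Lambda).
$$
The last arrow is a morphism of mixed Hodge structures.
\end{proof}

For powers of $\sigma_1(\alpha)$ with $\alpha$ of odd degree, only the spine matters.

\begin{lemma}\label{lem:spine}
Assume that the spines of all limits of $\Lambda$ have at most $s$ components. Let $\alpha\in H^k(X,x)$ with $k$ odd, let $j\ge1$ and $J:=j(k-1)$. Then $\lambda^*\sigma_1(\alpha)^j$ lies in $W_{J+s}H^J(\Lambda)$.
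\end{lemma}

\begin{proof}
\emph{Step 1: the family of spines.}
Take a proper surjection from a smooth projective variety $B$ onto the closure of $\Lambda$ in the moduli stack, such that the preimage $B^\circ$ of $\Lambda$ is dense. As $\Lambda$ is smooth, $H^*(\Lambda)\to H^*(B^\circ)$ is injective. By strictness, it suffices to bound the weight on $B^\circ$.

Forget the third marked point and apply the contraction morphism from stable maps to stable quotients, which replaces all unmarked tails by base points; see~\cite{MOP} and~\cite[Sec.~3.2]{CK}. We obtain a flat projective family $\cC\to B$ whose fibres are the spines, the union $\Sigma$ of the two marked sections, and a morphism
$$
\epsilon\colon\cC\setminus T\ \to\ X,\qquad \epsilon(\Sigma)=\{x\}.
$$
The base locus $T\subseteq\cC$ is closed and avoids $\Sigma$ as well as the nodes of the fibres. Over $B^\circ$, we have the original family of maps on $B^\circ\times\PP^1$.

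\smallskip\noindent
\emph{Step 2: extending $\alpha$.}
We claim that $\epsilon^*\alpha\in H^k(\cC\setminus T,\Sigma)$ extends to a class $\alpha'\in H^k(\cC,\Sigma)$. The obstruction lies in $H^{k+1}(\cC,\cC\setminus T)$. By excision, it suffices to extend $\epsilon^*\alpha$ across $T$ inside the smooth variety $\cC'$ obtained by removing the nodes of the fibres. Resolve the indeterminacy of $\epsilon$ by a proper birational morphism from a smooth variety to $\cC'$ which is an isomorphism outside $T$. The Gysin image of the pullback of $\alpha$ is the desired extension.

\smallskip\noindent
\emph{Step 3: the sign character.}
View $\alpha'$ as a class in $H_c^k(\cC\setminus\Sigma)$. Let $\pi\colon\mathcal P\to B$ be the $j$-th fibre power of $\cC\setminus\Sigma$ and let $\beta\in H^{jk}_c(\mathcal P)$ be the restriction of $\alpha'\times\dots\times\alpha'$. As $k$ is odd, the symmetric group acts on $\beta$ by the sign character. Hence $\beta\in H^{jk}(B,K)$, where $K$ is the direct summand of $R\pi_!\QQ$ belonging to this character.

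Consider a spine with $s'\le s$ components and with its marked points removed. Its compactly supported cohomology has a basis $\xi,\eta_1,\dots,\eta_{s'}$, where $\xi$ has degree one and weight zero, and each $\eta_i$ has degree two and weight two. The stalk of $R\pi_!\QQ$ is the $j$-th tensor power of this space. A tensor monomial containing some $\eta_i$ twice is fixed by a transposition and thus projects to zero in $K$. The remaining ones contain $l\le s$ factors $\eta_i$. They have degree $j+l$ and weight
$$
2l \ \le \ (j+l)+(s-j).
$$
By $(*)$, the class $\beta$ has weight at most $jk+s-j=J+s$.

Over $B^\circ$ we have $\mathcal P=B^\circ\times(\CC^*)^j$. Restrict $\beta$ to $H^{jk}(B^\circ,R\pi_!\QQ)$ and take the K\"unneth coefficient of $\xi^{\otimes j}$. This operation respects weights, and it gives $\pm\lambda^*\sigma_1(\alpha)^j$ by Remark~\ref{rem:mhs}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:vanish}]
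Set $v:=\sigma_r(\gamma)\in H^{k-1}(\Omega X)$. We have $\iota>k-1\ge2$. So we can fix $j$ with
$$
j \ > \ b+1,\qquad\text{where}\quad J:=j(k-1),\quad b:=\frac{J+n+2}{\iota}.
$$

We first show that $\lambda^*v^j$ vanishes on every $F_d$. By Remark~\ref{rem:mhs}, the class $\lambda^*v$ lies in a pure Hodge substructure of $H^{k-1}(F_d)$ of weight $k-1+r$. For $r=2$ this follows from the assumption. For $r=1$, note that $\lambda^*\circ\sigma_1$ factors through the image of $H^k(X)\to H^k(U)$, which is pure of weight $k$. Consequently, $\lambda^*v^j$ lies in a pure substructure of weight $J+rj$, and so does its restriction to the subvariety $\Lambda$ of Proposition~\ref{prop:section}.

On the other hand, this restriction lies in $W_{J+rb+1}$. This is Lemma~\ref{lem:spine} for $r=1$ and Lemma~\ref{lem:nodes} for $r=2$. Since $rb+1<rj$, the restriction is zero. By Proposition~\ref{prop:section}~(i), we obtain $\lambda^*v^j=0$ on $F_d$.

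Now let $\omega\colon(S^{k-1})^j\to\Omega U$ be the loop product of $j$ copies of $\hat g$. Proposition~\ref{prop:loops} gives $\omega^*v^j=0$. Let $\xi_1,\dots,\xi_j$ be the fundamental cohomology classes of the factors. Restriction to the factors shows $\omega^*v=\langle v,\hat g\rangle(\xi_1+\dots+\xi_j)$. The $\xi_i$ have even degree and hence commute. Thus
$$
0 \ = \ \omega^*v^j \ = \ j!\,\langle v,\hat g\rangle^j\,\xi_1\cdots\xi_j,
$$
and $\langle v,\hat g\rangle=0$ follows.
\end{proof}

\section{Proof of Theorems~\ref{thm:smooth}, \ref{thm:lt} and~\ref{thm:cox}}

We recall what is needed from rational homotopy theory.

\begin{remark}\label{rem:model}
Let $Y$ be a simply connected space with the homotopy type of a finite complex and let $(\bigwedge V,d)$ be its minimal Sullivan model. Then $V^i$ is dual to $\pi_i(Y)\otimes\QQ$, compatibly with the Hurewicz map~\cite[Thm.~15.11]{FHT}.
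\begin{enumerate}
\item Assume that $\pi_i(Y)$ is finite for all odd $i\le l$. Then $V^{\le l}$ is even, and $d$ vanishes on it for parity reasons. So $\Sym\,V^{\le l}\to H^*(Y)$ is bijective in degrees at most $l$ and injective in degree $l+1$.
\item Attach a cell to $Y$ along $g\colon S^k\to Y$. A model of the resulting space is obtained by adjoining a class $e$ of degree $k+1$, with all products with elements of positive degree being zero, and replacing $dy$ by $dy+\langle y,g\rangle e$ for $y\in V^k$; see~\cite[Prop.~13.12]{FHT}.
\end{enumerate}
\end{remark}

\begin{lemma}\label{lem:hopf}
Let $k\ge3$ be odd. Assume that $H^k(X)=0$ and that $\pi_i(X)$ is finite for all odd $i<k$. Then, for every $g\in\pi_k(X)$ of infinite order, there is a class $\gamma\in H^{k+1}(X^2,Y_2)$ with $\langle\sigma_2(\gamma),\hat g\rangle\ne0$.
\end{lemma}

\begin{proof}
Choose $y\in V^k$ with $\langle y,g\rangle\ne0$ and write $dy=\sum a_lb_l$ with $a_l,b_l\in\Sym\,V^{<k}$ of positive degree. Let $X_g$ arise from $X$ by attaching a $(k+1)$-ball $B$ along $g$. We regard $a_l,b_l$ as cohomology classes on $X$ and on $X_g$. The class $\sum a_lb_l$ is zero on $X$. It is non-zero on $X_g$ by Remark~\ref{rem:model}~(ii), because $H^k(X)=0$ makes $d$ injective on $V^k$.

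Since it restricts to zero on the diagonal $\Delta_X$, the class $\sum a_l\times b_l$ lifts to
$$
\tilde\gamma\ \in\ H^{k+1}\bigl(X_g\times X_g,\ (X_g\vee X_g)\cup\Delta_X\bigr).
$$
Let $\gamma$ be its restriction to $(X^2,Y_2)$. Pull $\tilde\gamma$ back to the pair $(B\times B,(B\vee B)\cup\Delta_{S^k})$. The boundary map identifies the $(k+1)$-th homology of this pair with $H_k(\Delta_{S^k})$. So it is generated by the diagonal of $B$. It is also generated by the relative cycle $S^{k-1}\times\Delta^2\to S^k\times S^k$ which evaluates the tautological family of loops in $S^k$ at two times.

The value of $\tilde\gamma$ on the first generator is non-zero, as $\sum a_lb_l\ne0$ on $X_g$. Its value on the second one is $\pm\langle\sigma_2(\gamma),\hat g\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lt}]
Assertion~(i) is Proposition~\ref{prop:vanish} for $r=1$.

We prove~(ii). By induction, we may assume that $\pi_i(X)$ is finite for all odd $i<k$. Then $H^k(X)$ is the kernel of $d$ on $V^k$. By~(i) and the surjectivity assumption, it vanishes on $\pi_k(X)$. Hence $H^k(X)=0$.

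Next we show by induction that $H^i(X)$ is pure of weight $i$ for $i<k$. A class in $W_{i-1}H^i(X)$ restricts to zero on $U$. It therefore vanishes on $\pi_i(X)$, and by Remark~\ref{rem:model}~(i) it is a sum of products of classes of smaller degree. Such sums form a pure substructure of weight $i$. So the class is zero.

Since $H^k(X)=0$, the group $H^{k+1}(X^2,Y_2)$ embeds into
$$
H^{k+1}(X^2,X\vee X) \ = \ \bigoplus_{i=2}^{k-1}H^i(X)\otimes H^{k+1-i}(X).
$$
Thus it is pure of weight $k+1$. If $\pi_k(X)$ were infinite, then some $g\colon S^k\to U$ would have infinite order in $\pi_k(X)$. Lemma~\ref{lem:hopf} would then contradict Proposition~\ref{prop:vanish} for $r=2$.

For the supplement, we use that $\pi_1(U)$ is finite~\cite{Br2}. The universal cover $U'\to U$ extends to a finite cover $X'\to X$ which is \'etale in codimension one. So $X'$ is a log terminal Fano variety of pseudoindex at least $\iota>2$. As $U'$ is simply connected, $H_3(U')$ is spanned by spheres. By~(i), it maps to zero in $H_3(X')$, and hence in $H_3(X)$. Since $H_3(U')\to H_3(U)$ is onto, $H^3(X)\to H^3(U)$ is zero. If $X$ has quotient singularities, then it is a rational homology manifold. As $X\setminus U$ has codimension at least two, this map is then also injective.
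\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
The variety $X=X_\reg$ is simply connected. Theorem~\ref{thm:lt}~(ii) shows that $\pi_k(X)$ is finite for all odd $k\le\iota$. Remark~\ref{rem:model}~(i) gives the remaining assertions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cox}]
The characteristic space $\widehat X\to X$ is a principal bundle for the torus with character group $\Cl(X)=H^2(X,\ZZ)$. The boundary map of its homotopy sequence is the natural surjection $\pi_2(X)=H_2(X,\ZZ)\to\Hom(H^2(X,\ZZ),\ZZ)$. So $\widehat X$ is simply connected, $\pi_2(\widehat X)$ is finite, and $\pi_k(\widehat X)=\pi_k(X)$ for $k\ge3$.

Theorem~\ref{thm:smooth} and Remark~\ref{rem:model}~(i) now give~(i) for $\widehat X$. For the link, use the Gysin sequence: for odd $k\le\iota$ we have $H^k(X)=0$, and multiplication by $K_X$ is injective on $H^{k-1}(X)$. Assertion~(ii) follows because $\overline X_\reg\setminus\widehat X$ has codimension at least two, so that $\pi_i(\widehat X)\to\pi_i(\overline X_\reg)$ is onto for $i\le3$.

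The injectivity in~(iii) is part of Theorem~\ref{thm:smooth}~(ii). It implies that the product of the classes of any $s$ prime divisors is non-zero. So these divisors have a common point.

Finally, as $X$ is rationally connected, we have ${\rm CH}_0(X)=\ZZ$. By~\cite[Thm.~1]{BS} and~\cite{Mu}, the Abel--Jacobi map then identifies the homologically trivial part of ${\rm CH}^2(X)$ with the intermediate Jacobian of $H^3(X)$. For $\iota\ge3$, the latter is zero. This proves~(iv).
\end{proof}

\end{document}
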